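\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{MOD}[THM]{Model}
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PRP}[THM]{Proposition}
\newtheorem{DEF}[THM]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\mP}{\mathbb P}
\newcommand{\mE}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Invariance principles for 2-valued environments]{Invariance principles for the orthant model and other 2-valued random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quenched invariance principle for every nearest-neighbour random walk in a 2-valued i.i.d.\ random environment that is genuinely $d$-dimensional, $d\ge4$. No ellipticity, symmetry, ballisticity or smallness of the disorder is assumed. For the orthant model we prove the same in all dimensions $d\ge3$ and at every density, with a positive definite covariance. In particular the zero-speed walk at $p=1/2$ is diffusive.
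\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper concerns random walk on the \emph{orthant model} and, more generally, random walk in any i.i.d.\ environment that takes just two values. Holmes and Salisbury introduced the orthant model in \cite{HS1}, and their analysis of its forward clusters \cite{HS2} was made with the walk in mind. That analysis says a good deal about the walk when the forward cluster is trapped in a cone. At densities near $1/2$ there is no such constraint, and connectivity does not decide even the order of magnitude of the displacement.

Let $\mu_0,\mu_1$ be probability measures on $\mc E=\{\pm e_1,\dots,\pm e_d\}$, with means $m_0,m_1$. We always assume that their supports together span $\R^d$. Fix $p\in(0,1)$. Under $\mP$ let $(\omega_x)_{x\in\Z^d}$ be i.i.d., with $\mP(\omega_x=1)=p=1-\mP(\omega_x=0)$. Under the \emph{quenched} law $P^\omega_x$ the walk $X$ starts at $x$, and from a site $z$ it takes a step with law $\mu_{\omega_z}$. The \emph{annealed} law is $P=\int P^\omega_o\,d\mP$. The corresponding expectations are $\mE$, $E^\omega_x$ and $E$, and variances are taken under $P$. Here are three examples.

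\begin{MOD}[the orthant model]\label{mod:orth}
$\mu_1$ is uniform on $\{e_1,\dots,e_d\}$ and $\mu_0$ is uniform on $\{-e_1,\dots,-e_d\}$.
\end{MOD}
\begin{MOD}
$\mu_1$ is uniform on $\mc E\setminus\{e_d\}$ and $\mu_0$ is the point mass at $e_d$.
\end{MOD}
\begin{MOD}
$\mu_0$ and $\mu_1$ are any two strictly positive laws on $\mc E$.
\end{MOD}

The first two extend planar models of \cite{HS2} to $d$ dimensions. The third is uniformly elliptic, with disorder of arbitrary strength.

\begin{DEF}
The walk satisfies a \emph{quenched invariance principle} if there are a deterministic vector $v$ and matrix $\Sigma$ such that, for $\mP$-a.e.\ $\omega$, the law of $\big((X_{\lfloor nu\rfloor}-nuv)/\sqrt n\big)_{u\ge0}$ under $P^\omega_o$ converges weakly to that of Brownian motion with covariance $\Sigma$.
\end{DEF}

For 2-valued environments, monotonicity of the velocity in $p$ was proved in \cite{HS3}. The law of large numbers with a deterministic velocity, in all dimensions, is very recent \cite{HS5}. An invariance principle for Model \ref{mod:orth} is known when $p$ is close enough to $0$ or $1$ \cite{HS4}. That result and the general quenched theorems \cite{BZ,RS} rest on regeneration times, so they require a non-zero speed. At zero speed, invariance principles are available for balanced environments \cite{L82,BD}, for small isotropic perturbations of simple random walk or Brownian motion in $d\ge3$ \cite{BK,SZ}, and when many coordinates of the walk do not feel the environment \cite{BSZ}. None of these theorems covers the orthant model at $p=1/2$.

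Our results are of two kinds. The first applies to all 2-valued models, and is proved in Sections \ref{sec:coupling} and \ref{sec:qip}.

\begin{THM}\label{thm:general}
Let $d\ge4$. For all $\mu_0,\mu_1$ and $p$ as above, the walk satisfies a quenched invariance principle. If $m_0$ and $m_1$ are not both zero, then for some $c>0$,
\begin{equation}\label{eq:rates}
E[X_n]=nv+O(n^{1/2-c}),\qquad \Cov(X_n)=n\Sigma+O(n^{1-c}).
\end{equation}
\end{THM}

The second concerns Model \ref{mod:orth}, and is proved in Sections \ref{sec:var}--\ref{sec:hit}.

\begin{THM}\label{thm:orthant}
For Model \ref{mod:orth} with $d\ge3$ and any $p\in(0,1)$:
\begin{enumerate}[label={\emph{(\Roman*)}}]
\item the walk satisfies a quenched invariance principle, and \eqref{eq:rates} holds;
\item $\Sigma$ is positive definite.
\end{enumerate}
\end{THM}

At $p=1/2$ symmetry gives $v=o$, so $X_{\lfloor nu\rfloor}/\sqrt n$ itself converges to a non-degenerate Brownian motion in almost every environment. Several questions are left open. In Theorem \ref{thm:general} the matrix $\Sigma$ can be singular (for instance if both laws live on $\{e_1,\dots,e_d\}$), and we do not determine its rank. For $d=3$ we treat only the orthant model. For $d=2$ the method gives nothing, and the conjecture of \cite{HS3} that the planar walk is recurrent at $p=1/2$ is not settled here.

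The starting point is the coupling of \cite{HS3}, in the two-sided form of \cite{HS5}. In it, the number of steps taken from sites of type $1$ is monotone in the environment and different trajectories cannot cross. (Non-crossing is used in a related way for one-dimensional dynamic environments in \cite{BHT}.) The main new tool is Theorem \ref{thm:tree}. It implies that a monotone quenched average is concentrated as soon as the walk is unlikely to visit any given site. For $d\ge4$ such visits are polynomially unlikely in every environment. For $d=3$ the available bound is only logarithmic. We use it to prove a limit theorem with an unidentified normalisation, and then use that theorem to make the bound polynomial.

Constants $c,C>0$ may change from line to line. Events indexed by $T$ hold \emph{with overwhelming probability} (w.o.p.) if their complements have probability $O(T^{-k})$ for every $k$, uniformly in any other parameters. We often use the following consequence of Markov's inequality and translation invariance. If an event for the increments of the walk holds w.o.p.\ under $P$, then for each $k$ the environment is w.o.p.\ such that the event has $P^\omega_x$-probability at least $1-T^{-k}$ for all $|x|\le T^k$.

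\section{Concentration for monotone decision trees}

In this section $V$ is a finite set and $(\omega_z)_{z\in V}$ are i.i.d.\ Bernoulli$(p)$ under $\mP$. A \emph{randomized decision tree} uses a seed that is independent of $\omega$. Given the seed, it reads coordinates of $\omega$ one at a time, and decides what to read next, or whether to stop, from the values read so far. It then outputs a number $f\in[0,1]$ determined by the seed and those values. Let $R$ be the set of coordinates read. For fixed $\omega$, let $F(\omega)$ be the mean of $f$ and let $\delta_z(\omega)$ be the probability that $z\in R$, both taken over the seed. The decision to read $z$ is made before $\omega_z$ is seen, so $\delta_z$ does not depend on $\omega_z$.

\begin{THM}\label{thm:tree}
Let $\kappa=1/(p(1-p))$. If $F$ is increasing, then for all $s,\delta>0$,
\[
\mP\big(|F-\mE F|\ge s\big)\le 2e^{-2s^2/(\kappa\delta)}+\frac{2\kappa}{s^2}\sum_{z\in V}\mP(\delta_z>\delta).
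\]
\end{THM}

For non-adaptive trees this is, up to constants, the read-$k$ inequality of \cite{GLSS}, which is also proved by relative entropy. The use of reading probabilities for adaptive algorithms goes back to \cite{OSSS,SS}. There they are averaged over $\omega$, whereas here they are not.

\begin{proof}
We bound the upper tail. The lower tail follows by considering $1-f$ and exchanging the symbols $0$ and $1$. Let $A=\{F\ge\mE F+s\}$, assume $\mP(A)>0$, and put $Q=\mP(\cdot\mid A)$. Order $V$, and set $\chi_z=\kappa(\omega_z-p)$ and
\[
q_z=Q(\omega_z=1\mid\omega_w,\,w<z)-p,\qquad \tilde q_z=Q(\omega_z=1\mid \omega_w,\,w\ne z)-p,
\]
with value $0$ when the conditioning is $Q$-null. Since $A$ is increasing, $q_z,\tilde q_z\in[0,1-p]$. We have $dQ/d\mP=\prod_z(1+q_z\chi_z)$, so by Pinsker's inequality
\begin{equation}\label{eq:pinsker}
\log\frac1{\mP(A)}=\sum_zE_Q\log(1+q_z\chi_z)\ge2\sum_zE_Q[q_z^2].
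\end{equation}

Fix the seed. Given $R$ and the values read, the unread coordinates are still i.i.d.\ under $\mP$. Integrating them out from last to first shows that $\prod_{z\notin R}(1+q_z\chi_z)$ has conditional mean $1$. By Hoeffding's lemma, for $\lambda>0$,
\[
e^{\lambda^2/8}\ge\mE\Big[e^{\lambda(f-\mE f)}\prod_{z\notin R}(1+q_z\chi_z)\Big]\ge E_Q\Big[e^{\lambda(f-\mE f)}\prod_{z\in R}(1+q_z\chi_z)^{-1}\Big].
\]
Jensen's inequality and $\log(1+x)\le x$ give
\[
\lambda(E_Qf-\mE f)-\lambda^2/8\le E_Q\sum_{z\in R}q_z\chi_z.
\]
Now average over the seed and take $\lambda=4s$. As $\delta_zq_z$ does not depend on $\omega_z$,
\[
2s^2\le\kappa\sum_zE_Q[\delta_zq_z\tilde q_z]\le\kappa\delta\sum_zE_Q[q_z\tilde q_z]+\kappa\sum_zQ(\delta_z>\delta),
\]
where the last step uses $0\le q_z\tilde q_z\le1$. Since $E_Q[q_z\tilde q_z]=E_Q[q_z^2]$, \eqref{eq:pinsker} yields
\[
2s^2\le\frac{\kappa\delta}2\log\frac1{\mP(A)}+\frac{\kappa}{\mP(A)}\sum_z\mP(\delta_z>\delta).
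\]
One of the two terms on the right is at least $s^2$, and the bound follows.
\end{proof}

\section{General models: The coupling}\label{sec:coupling}

Let $S^0,S^1$ be independent two-sided random walks with $S^r_0=o$ and step laws $\mu_0,\mu_1$. We call them the \emph{streams}. Given $x$ and $\omega$, consider the recursion
\begin{equation}\label{eq:rec}
I_{n+1}=I_n+\omega_{x+S^1_{I_n}+S^0_{n-I_n}}.
\end{equation}
Let $N$ be the solution with $N_0=0$. Then $X_n=x+S^1_{N_n}+S^0_{n-N_n}$ has law $P^\omega_x$, because each step takes an unused increment from the appropriate stream. From now on $P^\omega_x$ includes the streams.

Two properties of this construction will be used. First, if $I,I'$ solve \eqref{eq:rec} in environments $\omega\le\omega'$ and $I_t\le I'_t$, then $I_n\le I'_n$ for all $n\ge t$. Indeed, if $I_n=I'_n$ then both solutions consult the same site, and otherwise $I_{n+1}\le I_n+1\le I'_n$. Second, for $0\le i\le t$ let
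\[
Z_{t,i}=S^1_i+S^0_{t-i},
\]
and let $\nu_{t,i}$ be its law. The solution with $I_t=i$ describes a walk that starts from $x+Z_{t,i}$ and is driven by increments independent of $Z_{t,i}$.

Write $\bar S^r_k=S^r_k-km_r$ and $k_n=\lfloor E[N_n]\rfloor$, and define
\[
\Gamma_n=\bar S^1_{k_n}+\bar S^0_{n-k_n},\qquad G_T(x,z)=P^\omega_x(X_n=z\text{ for some }n\le T).
\]
Note that $\Gamma_n$ does not depend on $\omega$.

\begin{LEM}\label{lem:apply}
Let $\psi:\R^d\to[0,1]$, let $\varphi:\R\to[0,1]$ be increasing, let $n\le T$, and let $\nu$ be a finitely supported probability on $\Z^d$. Then
\[
F(\omega)=\sum_x\nu(x)E^\omega_x[\psi(\Gamma_n)\varphi(N_n)]
\]
has mean $E[\psi(\Gamma_n)\varphi(N_n)]$, and Theorem \ref{thm:tree} applies to it with $\delta_z\le\sum_x\nu(x)G_T(x,z)$.
\end{LEM}
\begin{proof}
The seed consists of $x$ and the streams, and the tree reads $\omega$ along the walk. Monotonicity is the first property above. The mean is given by translation invariance.
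\end{proof}

The next lemma replaces a fixed starting point by a spread-out one.

\begin{LEM}\label{lem:compare}
With $\psi,\varphi$ as above, suppose $\psi$ is $\lambda$-Lipschitz. For $0\le i\le t$ and $n\ge0$, let
\[
D=E^\omega_x[\psi(\Gamma_{t+n})\varphi(N_{t+n})]-\sum_y\nu_{t,i}(y)E^\omega_{x+y}[\psi(\Gamma_n)\varphi(i+N_n)].
\]
Then $-P^\omega_x(N_t<i)-C\lambda\sqrt t\le D\le P^\omega_x(N_t>i)+C\lambda\sqrt t$.
\end{LEM}
\begin{proof}
Let $N',\Gamma'$ belong to the walk described by the solution with $I_t=i$. The sum in $D$ is the mean of $\psi(\Gamma'_n)\varphi(i+N'_n)$. We have $N_{t+n}\le i+N_n'$ on $\{N_t\le i\}$, and the reverse inequality on $\{N_t\ge i\}$. Since $0\le k_{t+n}-k_n\le t$, the difference $\Gamma_{t+n}-\Gamma'_n$ is a sum of four increments of $\bar S^0$ or $\bar S^1$, each over at most $t$ indices. Its $L^1$ norm is therefore at most $C\sqrt t$.
\end{proof}

Let $\mc I_t$ be the set of integers in $[t^{19/20},t-t^{19/20}]$.

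\begin{LEM}\label{lem:both}
$N_t\in\mc I_t$ w.o.p.
\end{LEM}
\begin{proof}
Let $m=\lfloor t^{1/40}\rfloor$. Then $P(N_m=m)=E[p^{|\{S^1_0,\dots,S^1_{m-1}\}|}]$. Some coordinate of $S^1$ is a non-constant random walk, and it leaves any interval of length $2L$ within $CL^2$ steps with probability at least $1/2$. Taking $L=m^{1/3}$ gives $P(N_m=m)\le Ce^{-cm^{1/3}}$. The same bound holds for $P(N_m=0)$. So w.o.p.\ each of the first $\lfloor t/m\rfloor$ blocks of $m$ steps uses both streams.
\end{proof}

The invariance principle will be deduced from the following condition.
\begin{enumerate}[label=(H)]
\item There is $a>0$ such that, with $t=\lceil T^{19/20}\rceil$, we have $\sum_x\nu_{t,i}(x)G_T(x,z)\le T^{-a}$ w.o.p., uniformly in $i\in\mc I_t$ and $z\in\Z^d$.
\end{enumerate}

\begin{PRP}\label{prp:H4}
If $d\ge4$ and $m_0,m_1$ are not both zero, then \emph{(H)} holds.
\end{PRP}
\begin{proof}
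Both $i$ and $t-i$ are at least $k=T^{9/10}$. So in every environment the sum in (H) is at most
\begin{equation}\label{eq:add}
\sum_{k\le j,j'\le 2T}P(S^1_j+S^0_{j'}=z).
\end{equation}
Let $W$ be the linear span of all differences of two points in the support of the same $\mu_r$. The sum $S^1_j+S^0_{j'}$ lies in $jm_1+j'm_0+W$. It contains a sum of $\lfloor k\rfloor$ i.i.d.\ lattice vectors whose covariance has rank $\dim W$, so each term of \eqref{eq:add} is at most $Ck^{-\dim W/2}$. The images of $m_0,m_1$ span $\R^d/W$, which leaves three cases.

If $\dim W=d-2$, at most one term is non-zero, and \eqref{eq:add} is $O(k^{-1})$. If $\dim W=d-1$, the non-zero terms have $(j,j')$ on a line, and \eqref{eq:add} is $O(Tk^{-3/2})$. If $\dim W=d$, Hoeffding's inequality lets us discard the pairs with $|jm_1+j'm_0-z|>\sqrt T\log T$. There remain $O(T^{3/2}\log T)$ pairs, so \eqref{eq:add} is $O(T^{3/2}k^{-2}\log T)$. In each case $a=1/4$ works.
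\end{proof}

\section{General models: The invariance principle}\label{sec:qip}

In this section $d$ is arbitrary and we assume (H). Our goal is the following.

\begin{PRP}\label{prp:qip}
Under \emph{(H)} the walk satisfies a quenched invariance principle, and \eqref{eq:rates} holds.
\end{PRP}

Write $\bar N_n=N_n-E[N_n]$. Call $\gamma\in(0,1]$ \emph{admissible} if $|\bar N_n|\le n^\gamma$ w.o.p.\ under $P$. In that case $|\bar N_n|\le T^\gamma$ w.o.p., uniformly in $n\le T$, since the bound is trivial for $n\le T^\gamma$. Clearly $1$ is admissible. Put $b(\gamma)=\min(a/3,\gamma/20,1/40)$.

\begin{LEM}\label{lem:moments}
Let $\gamma$ be admissible and $b=b(\gamma)$. Then w.o.p., for all $n\le T$ and $|x|\le T^2$,
\begin{gather*}
|E^\omega_x[\bar N_n]|\le CT^{\gamma-b},\qquad |E^\omega_x[\bar N_n^2]-\Var N_n|\le CT^{2\gamma-b},\\
|E^\omega_x[\Gamma_n\bar N_n]-E[\Gamma_n\bar N_n]|\le CT^{1/2+\gamma-b}\log T.
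\end{gather*}
\end{LEM}
\begin{proof}
By a union bound we may fix $n$ and take $x=o$. Let $\psi,\varphi$ be fixed Lipschitz functions into $[0,1]$, with $\varphi$ increasing. Set
\[
U=E^\omega_o\Big[\psi\Big(\frac{\Gamma_n}{\sqrt T\log T}\Big)\varphi\Big(\frac{\bar N_n}{T^\gamma}\Big)\Big].
\]
We claim that w.o.p.\ $U$ lies in a deterministic interval of length $CT^{-b}$, and hence within $CT^{-b}$ of its mean.

Let $t=\lceil T^{19/20}\rceil$. If $n\le t$, then $U=\psi(o)\varphi(0)+O(T^{-b})$ w.o.p. Suppose that $n=t+n'$. Let $i^-$ and $i^+$ be the smallest and largest $i\in\mc I_t$ with $|i-E[N_t]|\le t^\gamma$. By admissibility and Lemma \ref{lem:both}, w.o.p.\ $P^\omega_o(N_t\notin[i^-,i^+])\le1/T$. Lemma \ref{lem:compare} then gives $F^--CT^{-b}\le U\le F^++CT^{-b}$, where
\[
F^\pm=\sum_y\nu_{t,i^\pm}(y)E^\omega_y\Big[\psi\Big(\frac{\Gamma_{n'}}{\sqrt T\log T}\Big)\varphi\Big(\frac{i^\pm+N_{n'}-E[N_n]}{T^\gamma}\Big)\Big].
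\]
By Lemma \ref{lem:apply}, $\mE F^+-\mE F^-\le C(t/T)^\gamma\le CT^{-b}$. By (H) and Theorem \ref{thm:tree} with $\delta=T^{-a}$, we have $|F^\pm-\mE F^\pm|\le T^{-a/3}$ w.o.p. This proves the claim.

W.o.p., the event that $|\bar N_n|\le T^\gamma$ and $|\Gamma_n|\le\sqrt T\log T$ has quenched probability at least $1-T^{-10}$. For $|g|,|r|\le1$, each of $r$, $r^2$ and the coordinates of $rg$ is a fixed linear combination of products $\psi(g)\varphi(r)$. The three bounds follow.
\end{proof}

\begin{LEM}\label{lem:half}
Every $\gamma\in(1/2,1]$ is admissible.
\end{LEM}
\begin{proof}
Let $\gamma>1/2$ be admissible. Then $b=b(\gamma)=\min(a/3,1/40)$ does not depend on $\gamma$. Given $n$, put $T=\lceil n^{1/(1+2b)}\rceil$ and split $[0,n]$ into $k\le CT^{2b}$ blocks of length at most $T$. From the increment of $N$ over a block of length $m$, subtract $E[N_m]$. W.o.p.\ the environment is such that these differences have conditional means $O(T^{\gamma-b})$, and are bounded by $T^\gamma$ outside an event of probability smaller than any prescribed power of $T$. By Azuma's inequality, for each $\ep>0$, w.o.p.\ $N_n$ is within
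\[
T^\ep\big(\sqrt k\,T^\gamma+kT^{\gamma-b}\big)\le CT^{\gamma+b+\ep}
\]
of a deterministic number, and hence within the same order of its mean. So every exponent in $\big(\frac{\gamma+b}{1+2b},1\big]$ is admissible. Iterating this from $\gamma=1$ proves the lemma.
\end{proof}

We will use an elementary fact. If $|f(m+n)-f(m)-f(n)|\le C(m+n)^\alpha$ for all $m,n$, with $\alpha<1$, then for some $L$,
\begin{equation}\label{eq:almostadd}
f(n)=nL+O(n^\alpha).
\end{equation}
Indeed $\lim_k2^{-k}f(2^kn)$ exists, is additive in $n$, and is within $O(n^\alpha)$ of $f(n)$.

\begin{proof}[Proof of Proposition \ref{prp:qip}]
Let $b=\min(a/3,1/40)$, $\ep=b/10$ and $\gamma=1/2+\ep$. Write $\bar X_n=X_n-X_0-E[X_n]$. The process $X_n-m_1N_n-m_0(n-N_n)$ is a quenched martingale, so
\[
E^\omega_x[\bar X_n]=(m_1-m_0)E^\omega_x[\bar N_n].
\]
We also have
\begin{equation}\label{eq:decomp}
\bar X_n=\Gamma_n+(m_1-m_0)\bar N_n+R_n,
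\end{equation}
where $R_n=(\bar S^1_{N_n}-\bar S^1_{k_n})+(\bar S^0_{n-N_n}-\bar S^0_{n-k_n})$. By Lemma \ref{lem:half} and Hoeffding's inequality, $|R_n|\le T^{1/4+\ep}$ and $|\bar X_n|\le CT^\gamma$ w.o.p.\ for $n\le T$. So by Lemma \ref{lem:moments}, w.o.p.\ for all $n\le T$ and $|x|\le T^2$,
\begin{equation}\label{eq:X}
|E^\omega_x[\bar X_n]|\le CT^{1/2+\ep-b},\qquad \big|E^\omega_x[\bar X_n\bar X_n^{\mathsf T}]-\Cov X_n\big|\le CT^{1+2\ep-b}.
\end{equation}
Apply the Markov property at time $m$, and \eqref{eq:X} with $T=m+n$. This shows that $E[X_n]$ and $\Cov X_n$ satisfy the hypothesis of \eqref{eq:almostadd}, with exponents $1/2-c$ and $1-c$ respectively, where $c=b/2$. This proves \eqref{eq:rates}.

Now let $T=\lceil n^{1-c}\rceil$ and cut the walk into blocks of $T$ steps. By Borel--Cantelli, almost every $\omega$ has the following properties for all large $n$ and all $|x|\le T^2$. Under $P^\omega_x$, the vector $X_T-x-Tv$ has mean $O(T^{1/2-c})$ and second moment $T\Sigma+O(T^{1-c})$. Moreover, by \eqref{eq:decomp} and Lemma \ref{lem:half},
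\[
P^\omega_x\Big(\max_{m\le T}|X_m-x-mv|>T^{1/2+c/4}\Big)\le T^{-10}.
\]
Both $(n/T)T^{1/2-c}$ and $T^{1/2+c/4}$ are $o(\sqrt n)$. So the conditional means of the blocks, and the oscillations within blocks, are negligible. The martingale functional central limit theorem, applied to the block increments minus their conditional means, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
If $m_0=m_1=o$, the environment is i.i.d., balanced and genuinely $d$-dimensional. For such environments the quenched invariance principle is the main theorem of \cite{BD}. In all other cases combine Propositions \ref{prp:H4} and \ref{prp:qip}.
\end{proof}

\section{Lower bounds on the variance for Model \ref{mod:orth}}\label{sec:var}

For the rest of the paper we consider Model \ref{mod:orth} with $d\ge3$. The \emph{height} of $x=(x^{[1]},\dots,x^{[d]})$ is $h(x)=\sum_ix^{[i]}$, and $\pi$ denotes orthogonal projection onto $\Pi=\{h=0\}$. Put
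\[
H_n=h(X_n-X_0)=2N_n-n,\qquad Y_n=\pi(X_n-X_0).
\]
In every environment, $Y$ is a martingale with bounded increments and conditional covariance $\pi/d$. So it obeys Azuma's inequality, and an invariance principle that is uniform in the environment and the starting point. With $y(x)=x^{[1]}-x^{[2]}$, which is a function of $\pi x$, the process $y(X_n)$ is a lazy simple random walk in every environment.

\begin{PRP}\label{prp:lower}
There is $c>0$ such that $\Var H_T\ge T^c$ for all large $T$.
\end{PRP}

The proof modifies the path at cut times of its projection. Cut times were used to decouple walks in random environments in \cite{BSZ}; for their number in the case of simple random walk see \cite{L96}.

\begin{proof}
\emph{Step 1: Switches.} Consider the step sequences $(e_1,\dots,e_d)$ and $(-e_d,\dots,-e_1)$. Both are self-avoiding, and they change the height by $d$ and $-d$. Their projections traverse the same closed loop in opposite directions. Call $s\le T-d$ a \emph{switch time} if steps $s+1,\dots,s+d$ form one of these sequences, and the sets
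\[
\pi X[0,s-1],\qquad\pi X[s,s+d],\qquad\pi X[s+d+1,T]
\]
are pairwise disjoint. Two switch times $s<s'$ satisfy $s'>s+d$, because $\pi X_{s'}=\pi X_{s'+d}$. Therefore exchanging the two sequences at a switch time does not change the set of switch times.

The annealed probability of a path is zero if some site is left both upwards and downwards. Otherwise it is $d^{-T}p^j(1-p)^{j'}$, where $j$ and $j'$ count the sites left upwards and downwards. An exchange translates the third piece of the path by a multiple of $(1,\dots,1)$, and the three pieces remain disjoint. So it multiplies the probability by $(p/(1-p))^{\pm d}$. Thus, given the path up to exchanges, the choices at the switch times are i.i.d.\ and non-degenerate. Hence
\begin{equation}\label{eq:switch}
\Var H_T\ge c\,E[\text{number of switch times}].
\end{equation}

\emph{Step 2: The past at a record.} Let $\tau_k$ be the first time that $y(X)=k$. Take $T^{1/4}\le k\le c\sqrt T$, with $c$ so small that $P(\tau_k\le T/2)\ge3/4$. There are of order $\sqrt T$ such $k$. By \eqref{eq:switch} it suffices to show that each $\tau_k$ is a switch time with probability at least $T^{-1/2+c}$.

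Consider the scales $r=4^j\in[T^{1/8},T^{1/4}]$. Call $r$ \emph{clear} if every site $x$ visited by time $\tau_k$ with $y(x)\ge k-\ep r$ satisfies $|\pi(x-X_{\tau_k})|\le r/8$. After reaching level $k-\ep r$, the process $y(X)$ reaches $k$ within $\ep r^2$ steps with probability at least $1-C\sqrt\ep$. In that many steps $Y$ moves further than $r/16$ with probability at most $C\ep$. So we can fix a small $\ep$ for which each scale is clear with probability at least $9/10$. Then with probability at least $1/2$, we have $\tau_k\le T/2$ and at least half of the scales are clear.

Condition on such a path. With probability at least $c$ the next steps are $e_1,\dots,e_d,-e_2,-e_2$, since these are taken from distinct unvisited sites. Let $z$ be the site then reached, and let $O=\pi X[0,\tau_k+d]$. We have $y(z)=k+2$, $O\subset\{y\le k+1\}$ and $\pi X_{\tau_k+d+1}\notin O$. Also $y<k$ before time $\tau_k$, and $y\ge k$ on the loop. So $\tau_k$ is a switch time if the projection of the walk from $z$ avoids $O$ for $T$ steps. We bound the probability of this in an arbitrary environment.

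\emph{Step 3: Escape.} Let $\tilde y=y-k-1$. Then $\tilde y(X)^+$ is a submartingale that vanishes when $\pi X\in O$. Let $\theta$ be the hitting time of $O$ by $\pi X$, let $\sigma_j$ be the first time that $|\pi(X-z)|\ge4^j$, and let
\[
a_j=E^\omega_z[\tilde y(X_{\sigma_j\wedge\theta})^+]=E^\omega_z[\tilde y(X_{\sigma_j})^+;\,\sigma_j<\theta].
\]
This sequence is increasing, with $a_0\ge1$.

Suppose $r=4^j$ is clear. Start the walk from $x$ with $|\pi(x-z)|\in[r,r+1]$ and $\tilde y(x)>0$. Let $\zeta$ be the first time that $y(X)\le k-\ep r$ or $|\pi(X-z)|\notin(r/4,4r)$. Because $r$ is clear, $\zeta\le\sigma_{j+1}\wedge\theta$. An annulus in $\Pi$ is connected, since $\dim\Pi\ge2$. So the uniform invariance principle for $Y$ gives $P^\omega_x(y(X_\zeta)\le k-\ep r)\ge c$. As $\tilde y(X)$ is a martingale and $\tilde y(x)\le Cr$,
\[
E^\omega_x[\tilde y(X_\zeta)^+]=\tilde y(x)+E^\omega_x[\tilde y(X_\zeta)^-]\ge\tilde y(x)+cr\ge(1+c)\tilde y(x).
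\]
Hence $a_{j+1}\ge(1+c)a_j$ at each clear scale.

Choose $J$ with $4^J\in[\sqrt T\log T,4\sqrt T\log T]$. There are at least $c\log T$ clear scales, so $T^c\le a_J\le C4^JP^\omega_z(\sigma_J<\theta)$. Since $\sigma_J>T$ w.o.p., we conclude that $P^\omega_z(\theta>T)\ge T^{-1/2+c}$, for a smaller $c$.
\end{proof}

Under (H), any polynomial lower bound improves itself to a linear one.

\begin{PRP}\label{prp:nondeg}
If \emph{(H)} holds for Model \ref{mod:orth} with $d\ge3$, then $\Sigma$ is positive definite.
\end{PRP}
\begin{proof}
The matrix $\Sigma$ is invariant under permutations of the coordinates, and it equals $\pi/d$ on $\Pi$. So it suffices to rule out $\Var N_n=o(n)$.

Let $\gamma_*$ be the infimum of the admissible exponents. By Proposition \ref{prp:lower} and Lemma \ref{lem:half}, $0<\gamma_*\le1/2$. Put $b=b(\gamma_*)$ and $\gamma=\gamma_*+\ep$, with $\ep$ small. By Lemma \ref{lem:moments} and the Markov property, $\Var N_n$ satisfies the hypothesis of \eqref{eq:almostadd} with $\alpha=2\gamma-b<1$. So if $\Var N_n=o(n)$, then $\Var N_n=O(n^{2\gamma-b})$.

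Repeat the block argument of Lemma \ref{lem:half} with $T=\lceil n^{1/(1+b)}\rceil$. There are $O(T^b)$ blocks. Their conditional means sum to $O(T^\gamma)$, their conditional variances sum to $O(T^{2\gamma})$, and after truncation each is bounded by $T^\gamma$. Freedman's martingale version of Bernstein's inequality \cite{F} gives $|\bar N_n|\le T^{\gamma+\ep}$ w.o.p. Thus every exponent above $(\gamma_*+2\ep)/(1+b)$ is admissible. For small $\ep$ this contradicts the definition of $\gamma_*$.
\end{proof}

This proves Theorem \ref{thm:orthant} for $d\ge4$. It remains to verify (H) when $d=3$.

\section{Scaling limits for Model \ref{mod:orth} in 3 dimensions}\label{sec:3d}

From now on $d=3$. We measure heights on the scale
\[
M(T)=\Big(E\Big[\max_{n\le T}H_n^2\Big]\Big)^{1/2},
\]
which is increasing and satisfies $T^c\le M(T)\le T$ for large $T$. We begin with two a priori estimates.

\begin{LEM}\label{lem:log}
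There is $r_0$ such that the following hold in every environment.
\begin{enumerate}[label={\emph{(\alph*)}}]
\item If $r\ge r_0$, $R\ge4r$ and $|\pi x|\ge2r$, then under $P^\omega_x$ the process $|\pi X|$ exceeds $R$ before entering $[0,r]$ with probability at least $c/\log(R/r)$.
\item For large $T$,
\[
G_T(x,z)\le\frac C{\log T}\Big(1+\log^+\frac{\sqrt T\log T}{1+|\pi(x-z)|}\Big).
\]
\end{enumerate}
\end{LEM}
\begin{proof}
On the plane $\Pi$, the function $g(w)=\log|w|+|w|^{-1/2}$ has Laplacian $|w|^{-5/2}/4$ and third derivatives $O(|w|^{-3})$. So $g(\pi X_n)$ is a submartingale while $|\pi X_n|\ge r_0$. Optional stopping gives (a). For (b) take $z=o$ and $R=\sqrt T\log T$. Stop $|\pi X|$ when it leaves $(r_0,2R)$, and note that $\max_{n\le T}|Y_n|<R$ w.o.p.
\end{proof}

\begin{LEM}\label{lem:tails}
\begin{enumerate}[label={\emph{(\alph*)}}]
\item $P(\max_{n\le T}|H_n|\ge uM(T))\le Ce^{-cu}$ for all $T\ge1$ and $u>0$.
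\item With $c_0=\min(p,1-p)/4$, we have $|H_t|\le(1-2c_0)t$ w.o.p.
\end{enumerate}
\end{LEM}
\begin{proof}
We treat upward deviations; downward ones are handled in the same way. Let $\tau_l$ now be the hitting time of height $l\ge0$. Given the path up to $\tau_l$, the environment at heights $\ge l$ is i.i.d.

(a) Put $k=\lceil M(T)\rceil$. Continue the walk from $X_{\tau_l}$ using new two-sided streams, and compare it with the solution of \eqref{eq:rec} that has $I_0=k$. That solution starts at height $l+2k$. Until it goes below $l$ it consults only fresh sites, so until then its height increments have the annealed law of $H$. By Chebyshev's inequality it stays in $[l,l+4k]$ for $T$ steps with probability at least $3/4$. The walk cannot cross it. Hence $P(\tau_{l+4k+1}\le T)\le P(\tau_l\le T)/4$, and (a) follows.

(b) The types of the sites $X_{\tau_0},X_{\tau_1},\dots$ are i.i.d. If $H_t\ge t/2$, the walk has left at least $t/2$ of them. Outside an event of exponentially small probability it has then made at least $(1-p)t/3$ downward steps, and so $H_t\le t-2(1-p)t/3$.
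\end{proof}

Let $\Lambda(t)=\exp((\log t)^{1/3})$. Call $t$ \emph{good} if $M(\lceil t\Lambda(t)\rceil)\ge M(t)\log^4t$. There are infinitely many good $t$. Otherwise, along a sequence $t_{j+1}=\lceil t_j\Lambda(t_j)\rceil$ we would have $\log M(t_j)=o(\log t_j)$, contradicting $M(T)\ge T^c$. Call $T$ \emph{regular} if $t\Lambda(t)\le T\le t\Lambda(t)^5$ for some good $t$.

Define
\[
D_T=\{x:|\pi x|\le\sqrt T\log T,\ |h(x)|\le M(T)\log^2T\}.
\]
Let $\Delta_T(\omega)$ be the maximum, over $x\in D_T$ and $n\le T$, of the Prokhorov distance between the laws of $(Y_n/\sqrt T,H_n/M(T))$ under $P^\omega_x$ and under $P$.

\begin{PRP}\label{prp:uniform}
$\Delta_T\to0$ in probability as $T\to\infty$ through regular values.
\end{PRP}
\begin{proof}
Let $t$ be a good integer for $T$, and put $s=(\log T)^{-1/10}$. Then $\sqrt{t/T}\le s$ and $sM(T)\ge M(t)\log^3t$ for large $T$. Fix Lipschitz functions $\psi,\varphi$ into $[0,1]$, with $\varphi$ increasing, and let
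\[
U_n(x)=E^\omega_x\big[\psi(\Gamma_n/\sqrt T)\,\varphi(H_n/M(T))\big].
\]
We first show that $U_n(x)-\mE U_n(o)\to0$ in probability, uniformly over $n\le T$ and $x\in D_T$. The failure probability supplied by Theorem \ref{thm:tree} will be too large for a union bound over all $(n,x)$, so we must reduce the number of cases.

Put $w=\min(sM(T),(1-2c_0)t)$. By Lemma \ref{lem:tails}, w.o.p.\ for all $|x|\le T^2$,
\begin{equation}\label{eq:short}
P^\omega_x\Big(|H_t|>w\ \text{ or }\ \max_{m\le t}|H_m|>sM(T)\Big)\le1/T.
\end{equation}
Assume this. For $n<t$ we get $U_n(x)=\psi(o)\varphi(0)+O(s)$. For $n\ge t$, let $n'=t\lfloor n/t\rfloor-t$. Then $U_n(x)=U_{t+n'}(x)+O(s)$.

Let $g=\lfloor c_0w\rfloor$ and $\mc L=2g\Z+\{0,1\}$. For $x\in D_T$ choose $l^\pm\in\mc L$, with the parity of $h(x)+t$, such that $\pm(l^\pm-h(x))\in[w,w+2g]$. Since $w+2g\le t$, the integers $i^\pm=(l^\pm-h(x)+t)/2$ lie in $[0,t]$. The point $x+Z_{t,i^\pm}$ has height $l^\pm$, and $|l^\pm-h(x)|\le2sM(T)$. So Lemma \ref{lem:compare} and \eqref{eq:short} give
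\begin{equation}\label{eq:sandwich}
\sum_y\nu_{t,i^-}(y)U_{n'}(x+y)-Cs\le U_n(x)\le\sum_y\nu_{t,i^+}(y)U_{n'}(x+y)+Cs.
\end{equation}

Tile each lattice plane $\{h=l\}$ by \emph{cells}, namely translates of
\[
\{j(e_1-e_2)+j'(e_2-e_3):0\le j,j'<\rho\},\qquad\rho=\lceil s\sqrt t\rceil.
\]
The vector $Z_{t,i}$ contains a sum of at least $t/2$ steps from one stream, and this sum is multinomial up to sign. Translation by $e_1-e_2$ or $e_2-e_3$ therefore changes $\nu_{t,i}$ by $O(t^{-1/2})$ in total variation. So the law of $x+Z_{t,i^\pm}$ is within $Cs$ of a mixture of uniform laws on cells. These cells have heights in $\mc L$, and we may keep only those that meet $\{|\pi z|\le2\sqrt T\log T\}$. Since $M(T)\le T$, the number of pairs $(n',\text{cell})$ that arise, over all $n$ and $x$, is at most
\[
(T/t)^C(\log T)^C\le\exp\big(C(\log T)^{1/3}\big).
\]

By Lemma \ref{lem:log}(b), the average of $G_T(\cdot,z)$ over a cell is at most
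\[
\frac{C\log(\sqrt T\log T/\rho)}{\log T}\le C(\log T)^{-2/3},
\]
for every $z$ and $\omega$. By Lemma \ref{lem:apply} and Theorem \ref{thm:tree}, the average of $U_{n'}$ over a given cell is within $s$ of $\mE U_{n'}(o)$, except with probability $2\exp(-c(\log T)^{7/15})$. As $7/15>1/3$, with probability tending to $1$ this holds for all the pairs at once. Then \eqref{eq:sandwich} shows that every $U_n(x)$ is within $Cs$ of the deterministic number $\mE U_{n'}(o)$. That number is therefore within $o(1)$ of $\mE U_n(o)$, as required.

The annealed laws of $(\Gamma_n/\sqrt T,H_n/M(T))$, $n\le T$, form a tight family, and the products $\psi\varphi$ determine weak convergence. So the proposition holds with $\Gamma_n$ in place of $Y_n$.

Finally, \cite[Theorem 1]{HS5} states that in any 2-valued i.i.d.\ environment $X_n/n$ converges $P$-a.s.\ to a deterministic limit. Hence $\bar N_n/T\to0$ in $P$-probability, uniformly in $n\le T$. Since $M(T)\le T$, what we have just proved transfers this to $P^\omega_x$, uniformly in $x\in D_T$. By Doob's inequality for the streams, $|Y_n-\pi\Gamma_n|/\sqrt T\to0$ in the same sense.
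\end{proof}

\begin{PRP}\label{prp:limit}
Every sequence of regular $T\to\infty$ has a subsequence with the following property, for some constants $\sigma\ge0$ and $\beta$. For a.e.\ $\omega$ and all choices of $x_T$ with $|\pi x_T|\le\sqrt T$ and $|h(x_T)|\le M(T)$, under $P^\omega_{x_T}$,
\[
\Big(\frac{Y_{\lfloor uT\rfloor}}{\sqrt T},\frac{H_{\lfloor uT\rfloor}}{M(T)}\Big)_{u\in[0,1]}\Longrightarrow\Big(\frac{B_u}{\sqrt3},\ \sigma B'_u+\beta u\Big)_{u\in[0,1]}.
\]
Here $B$ and $B'$ are independent standard Brownian motions in $\Pi$ and $\R$. Along the subsequence, for $u\in(0,1]$,
\begin{equation}\label{eq:ratio}
\frac{M(uT)}{M(T)}\to\Big(E\max_{u'\le u}(\sigma B'_{u'}+\beta u')^2\Big)^{1/2}\in(0,\sqrt u\,].
\end{equation}
Moreover, all sufficiently large $T$ are regular.
\end{PRP}
\begin{proof}
Pass to a subsequence along which $\Delta_T\to0$ a.s.\ and the annealed laws of the rescaled pair converge at all rational times. By Lemma \ref{lem:tails}(a) and Borel--Cantelli, for a.e.\ $\omega$ the walk from $x_T$ stays in $D_T$ up to time $T$ with probability tending to $1$. By the Markov property, the increments of the rescaled pair are then asymptotically independent, with the corresponding annealed laws.

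Suppose $n_T=o(T)$, and let $\nu$ be a subsequential limit of the annealed laws of $H_{n_T}/M(T)$. For every $k$, the convolution power $\nu^{*k}$ is a limit of the laws of $H_{kn_T}/M(T)$, and so has second moment at most $1$. Thus $\nu$ is the point mass at $0$. Together with $\Delta_T\to0$ and the strong Markov property, this shows that increments over $o(T)$ steps after any stopping time tend to zero in probability. That is Aldous's criterion for tightness \cite{A}.

The jumps of the rescaled pair tend to zero. So the limit is continuous with stationary independent increments, that is, a Brownian motion with drift. Its law is determined by the annealed limits, and its first component is $B/\sqrt3$. The covariance of the two components is a vector in $\Pi$ that is invariant under permutations of the coordinates, so it vanishes.

Integrating over $\omega$ gives the same limit under $P$, and Lemma \ref{lem:tails}(a) gives the convergence in \eqref{eq:ratio}. The limit equals $1$ at $u=1$, so it is positive. The $L^2$ norm of $\max_{u'\le1}|\sigma B'_{u'}+\beta u'|$ is convex and even in $\beta$, so it increases with $|\beta|$. Brownian scaling then gives the bound $\sqrt u$.

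It follows that $M(T/2)\le\frac34M(T)$ for all large regular $T$. Let $t$ be large and good, and put $t'=\lceil t\Lambda(t)\rceil$. Every integer from $t'$ to $\lceil t'\Lambda(t')\rceil$ is regular. So
\[
M(\lceil t'\Lambda(t')\rceil)\ge(4/3)^{\lfloor\log_2\Lambda(t')\rfloor}M(t')\ge M(t')\log^4t',
\]
and $t'$ is good. The intervals of regular values given by $t$ and $t'$ overlap. By induction all large $T$ are regular.
\end{proof}

\section{Hitting probabilities for Model \ref{mod:orth}}\label{sec:hit}

Proposition \ref{prp:limit} has no rate of convergence. We obtain one for hitting probabilities from the independence of the environment in disjoint annuli.

\begin{PRP}\label{prp:hit}
Let $d=3$. There is $a>0$ such that w.o.p.\ $G_T(x,o)\le T^{-a}$ for all $x$ with $|\pi x|>T^{1/4}$.
\end{PRP}
\begin{proof}
Let $K$ be a large integer. In this proof $c$ and $C$ do not depend on $K$. Put $r_j=K^j$ and $M_j=M(r_j^2)$, so that $M_{j+1}\ge KM_j/2$ for large $j$, by \eqref{eq:ratio}. Define boxes and tubes
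\[
\mc B_j=\{x:|\pi x|\le r_j,\ |h(x)|\le M_j\},\qquad\mc T_j=\{x:|\pi x|\le2r_j\}.
\]
Let $\partial\mc B_j$ be the set of sites of $\mc B_j$ with a neighbour outside it, and let
\[
\alpha_j=\max_{x\in\partial\mc B_{j+1}}P^\omega_x\big(X\text{ hits }\mc B_j\cup\{|h|>M_{j+2}\}\text{ before leaving }\mc T_{j+1}\big).
\]
This depends only on the environment in $\mc B_{j+2}\setminus\mc B_j$. Call $j$ \emph{bad} if $\alpha_j>K^{-1/4}$.

\emph{Step 1: $\mP(j\text{ is bad})\to0$ as $j\to\infty$, if $K$ is large.} Divide $\pi X$ by $r_{j+1}$, heights by $M_{j+1}$ and time by $r_{j+1}^2$. Let $A=C\log K$. Apply Proposition \ref{prp:limit} with $T=\lceil Ar_{j+1}^2\rceil$. Along subsequences, the rescaled walk from a maximising $x$ converges on $[0,A]$ to a process $(\mc Y,\mc H)$. Here $\sqrt3\,\mc Y$ is a planar Brownian motion, and $\mc H$ is an independent Brownian motion with variance $\sigma^2$ and drift $\beta$. The normalisation by $M_{j+1}$ gives $c\le\sigma+|\beta|\le C$. The starting point satisfies $\max(|\mc Y_0|,|\mc H_0|)=1$.

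For large $j$, the event in the definition of $\alpha_j$ forces the rescaled path into one of three closed events:
\begin{enumerate}[label=(\roman*)]
\item $|\mc Y|\le3$ throughout $[0,A]$;
\item $|\mc H|$ reaches $K/2$ by time $A$;
\item the set $\mc K=\{|\mc Y|\le2/K,\ |\mc H|\le2/K\}$ is hit by time $A$.
\end{enumerate}
For the limit process, (i) and (ii) have probability at most $C/K$, if the constant in $A$ is large enough. So does the event that $\mc K$ is hit before time $K^{-1/2}$.

After hitting $\mc K$, the process stays in $2\mc K$ for time $K^{-2}$ with probability at least $c$. For $u\ge K^{-1/2}$ we have $P(|\mc Y_u|\le4/K)\le CK^{-3/2}$. The expected time that $|\mc H|\le4/K$ during $[0,A+1]$ is at most $C\sqrt A/K$, since $\sigma$ or $|\beta|$ is bounded below. By independence, the expected time spent in $2\mc K$ during $[K^{-1/2},A+1]$ is at most $C\sqrt A\,K^{-5/2}$. So (iii) has probability at most $C\sqrt A\,K^{-1/2}$.

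For large $K$ the total is less than $K^{-1/3}$. By the portmanteau theorem, a.s.\ only finitely many $j$ in the subsequence are bad. Every sequence has such a subsequence, which proves Step 1.

\emph{Step 2: Counting visits.} Let $j_1=\lfloor\log T/(4\log K)\rfloor$, $j_0=\lfloor j_1/2\rfloor$ and $J=j_1-j_0$. A \emph{$j$-visit} begins when the walk enters $\mc B_j$, and ends when it next leaves $\mc T_j$. The following $j$-visit begins at the next return to $\mc B_j$. Each $j$-visit is contained in a $(j+1)$-visit. Let $V_{j_1}$ be the number of $j_1$-visits that begin by time $T$. For $j<j_1$, let $V_j$ be the number of $j$-visits contained in those.

Start from $x$ with $|\pi x|>T^{1/4}$. Then $x\notin\mc B_{j_1}$, so every $(j+1)$-visit with $j<j_1$ begins on $\partial\mc B_{j+1}$. It contains a $j$-visit with conditional probability at most $\alpha_j$. By Lemma \ref{lem:log}(a), each $j$-visit is the last one in its $(j+1)$-visit with conditional probability at least $c/\log K$. The same lemma, with $R=T+2r_{j_1}$, gives $E^\omega_x[V_{j_1}]\le C\log T$. If the walk hits $o$ by time $T$ then $V_{j_0}\ge1$. Therefore
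\[
G_T(x,o)\le E^\omega_x[V_{j_0}]\le C\log T\prod_{j_0\le j<j_1}(C\alpha_j\log K).
\]
Fix $K$ so large that Step 1 applies and $CK^{-1/8}\log K\le1/2$. If at most half of the indices $j\in[j_0,j_1)$ are bad, the right side is at most $C2^{-J}\log T$. This is at most $T^{-a}$ for some $a>0$ and all large $T$.

Otherwise there are at least $J/4$ bad indices of the same parity. The $\alpha_j$ with $j$ of one parity are independent. So this has probability at most $2^{J+1}\ep_T^{J/4}$, where $\ep_T=\sup_{j\ge j_0}\mP(j\text{ is bad})\to0$. Since $J$ is of order $\log T$, this is smaller than any power of $1/T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orthant}]
Let $d=3$ and $t=\lceil T^{19/20}\rceil$. The law $\nu_{t,i}$ lives on a plane of constant height, and its atoms have size at most $C/t$. So it gives mass at most $CT^{1/2}/t$ to $\{x:|\pi(x-z)|\le T^{1/4}\}$. By translation invariance, Proposition \ref{prp:hit} bounds $G_T(x,z)$ for all other $x$, and (H) follows. For $d\ge4$, (H) is Proposition \ref{prp:H4}. In both cases (I) follows from Proposition \ref{prp:qip}, and (II) from Proposition \ref{prp:nondeg}.
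\end{proof}

\end{document}
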